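\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\HH{\mathbb H}
\def\CP{\mathbb{CP}}
\def\eps{\epsilon}
\def\cE{\mathscr E}
\def\cL{\mathscr L}
\def\cK{\mathscr K}
\def\cP{\mathscr P}
\def\cD{\mathscr D}
\def\cW{\mathcal W}
\def\sa{\mathsf a}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\pr}{pr}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}
\sloppy
\title{The Einstein-Maxwell Equations, Surgery, and Stable Existence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every smooth compact oriented $4$-manifold admits Riemannian solutions of the Einstein-Maxwell equations after connected sum with suitably many copies of $\CP_2$ and $\overline{\CP}_2$. The solutions are neither Einstein nor conformally K\"ahler. They come from a surgery theorem, in which closed geodesics of an Einstein manifold are replaced by small, nearly extremal charged black holes.
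\end{abstract}

A Riemannian metric $h$ and a real $2$-form $F$ on an oriented $4$-manifold solve the {\em Einstein-Maxwell equations} if
\begin{equation}\label{em}
dF=0,\qquad d\star F=0,\qquad [\Ric+F\circ F]_0=0,
\end{equation}
where $(F\circ F)_{jk}={F_j}^\ell F_{\ell k}$ and $[\ ]_0$ is the trace-free part. The scalar curvature of $h$ is then constant. Einstein metrics provide solutions, and so do K\"ahler metrics of constant scalar curvature.

Which compact $4$-manifolds carry solutions? LeBrun \cite{leb1} observed that every complex surface of K\"ahler type does, and that certain other manifolds, such as $S^1\times S^3$, do not. He conjectured that there are many compact solutions having nothing to do with K\"ahler geometry. The new examples he then found \cite{leb2,leb3}, like those of \cite{am}, are still conformally K\"ahler. The stock of compact Einstein manifolds has grown considerably \cite{and,fp,oz,ls}, and there are new non-compact solutions of \eqref{em} \cite{ad}, but these constructions all produce manifolds of special kinds.

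We will show that, after stabilization, there is no topological restriction at all.

\begin{main}\label{stable}
Let $M$ be any smooth compact connected oriented $4$-manifold. For all sufficiently large $k$ and $\ell$ with $\ell-k=\sign(M)$, the manifold
$$M\,\#\,k\CP_2\,\#\,\ell\overline{\CP}_2$$
carries a solution of \eqref{em} whose metric has negative scalar curvature and is not Einstein.
\end{main}

This is an analogue of Taubes's theorem \cite{tau1} on the stable existence of anti-self-dual metrics. If $k,\ell\geq2$, these manifolds have vanishing Seiberg-Witten invariants, and so are not symplectic for either orientation \cite{tau2}. Thus the solutions are not conformally K\"ahler, and by \cite[Theorem B]{leb2} they are not strongly Hermitian. This confirms LeBrun's conjecture in a strong form. In the simply connected case, we can also prescribe the signature.

\begin{main}\label{simply}
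If $M$ is also simply connected, then $M\#k(\CP_2\#\overline{\CP}_2)$ carries such a solution for all sufficiently large $k$. So does the spin manifold $k(S^2\times S^2)$.
\end{main}

Both results come from a surgery theorem. Call an Einstein metric $g$, with $\Ric=3\lambda g$, {\em infinitesimally rigid} if every solution of the linearization of this equation, with $\lambda$ fixed, is a Lie derivative of $g$. Call a closed geodesic {\em non-degenerate} if it has no non-zero periodic normal Jacobi field.

\begin{main}\label{surgery}
Let $(X,g)$ be a compact oriented infinitesimally rigid Einstein $4$-manifold. Let $\gamma_1,\dots,\gamma_n$ be disjoint non-degenerate simple closed geodesics, each with non-trivial holonomy. Suppose that
\begin{equation}\label{neutral}
\textstyle\sum q_i[\gamma_i]=0\in H_1(X,\RR)
\end{equation}
for some non-zero real numbers $q_i$. Let $X_\gamma$ be obtained by surgery on the $\gamma_i$, with any framings. Then, for all small $\eps>0$, $X_\gamma$ carries a non-Einstein solution $(h_\eps,F_\eps)$ of \eqref{em} with the same scalar curvature as $g$. As $\eps\to0$, $h_\eps\to g$ and $F_\eps\to0$ locally uniformly away from the $\gamma_i$.
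\end{main}

The idea comes from the examples on $S^2\times S^2$ in \cite[\S3]{leb2}. These are Riemannian Reissner-Nordstr\"om metrics, and at one end of the family they converge to the round $S^4$ away from a great circle. They thus perform a surgery on that circle. An uncharged black hole could not do this, because the length of its time circle is proportional to its mass. A nearly extremal one can be arbitrarily small while its time circle has any prescribed length.

In Lorentzian signature, Hintz \cite{hin} has glued small uncharged black holes along timelike geodesics. The difficulty specific to our problem is that a nearly extremal black hole has a long throat modeled on $\HH^2\times S^2$, where the linearized equations have infinitely many zero modes; cf.\ \cite{msy}. We deal with these by using weights that depend on the spherical harmonic degree, and by constructing only a right inverse. The Liouville theorem this requires is proved in \S\ref{models}, using the conformally K\"ahler structure of the models. Theorem \ref{surgery} is proved in \S\ref{gluing}, and Theorems \ref{stable} and \ref{simply} in \S\ref{examples}.

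\section{Preliminaries}\label{prelim}

It is convenient to divide $F$ by $\sqrt2$. Solutions with scalar curvature $12\lambda$ are then the critical points $z=(h,F)$ of
$$\int(\mathrm{Scal}-6\lambda-F_{ab}F^{ab})\,d\mu ,$$
where $F$ is closed. A pair $v=(k,a)$, consisting of a symmetric $2$-tensor and a $1$-form, acts by $z+v=(h+k,F+da)$. Let $\cE(z)$ be the gradient of the action with respect to a fixed background metric. Its linearization $\cL$ is formally self-adjoint. The infinitesimal gauge transformations are
$$\cK_z\zeta=(\Lie_\xi h,\ \iota_\xi F+d\phi),\qquad\zeta=(\xi,\phi).$$
On a compact manifold, for every $z$, every $\zeta$ and every closed $1$-form $\alpha$,
\begin{equation}\label{noether}
\int\langle\cE(z),\cK_z\zeta+(0,\alpha)\rangle\,d\mu=0 .
\end{equation}
The pair $(\cL,\cK^*)$ is overdetermined elliptic. We write $\cL_g$ for the linearization at $(g,0)$. It acts separately on $k$ and $a$, and on $a$ it is a multiple of $d^*d$.

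Fix $\eta=1/10$. Each space we use will have a length scale $\rho$, and $S=O(f)$ will mean that $\rho^j|\nabla^jS|\leq C_jf$ for every $j\geq0$, with constants independent of $\eps$.

Now take $(X,g)$ as in Theorem \ref{surgery}, and put $\gamma=\bigcup\gamma_i$. We often omit the index $i$. Near $\gamma_i$ we use Fermi coordinates with respect to a uniformly rotating periodic normal frame. These consist of $\sigma\in\RR/\ZZ$ and polar coordinates $(x,\vartheta,\varphi)$ on the normal space. For $p=(T,\theta)$, set $\tau=T\sigma$ and
$$g^\lambda_p=(1-\lambda x^2)\,d\tau^2+\frac{dx^2}{1-\lambda x^2}+x^2\bigl(d\vartheta^2+\sin^2\!\vartheta\,(d\varphi+\theta\,d\sigma)^2\bigr).$$
This metric has constant curvature $\lambda$. It agrees with $g$ up to $O(x^2)$ when $p=p^0=(T^0,\theta^0)$ records the length and holonomy angle of $\gamma_i$. Changing $\theta^0$ by $2\pi$ changes the framing, so we may use the framing prescribed in the theorem. Then $X_\gamma$ is $X-\gamma$ with a $2$-sphere added at $x=0$ for each $i$, where $\sqrt x\,e^{2\pi i\sigma}$ is a normal coordinate.

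Extend $x$ to a smooth positive function on $X-\gamma$, and take $\rho=x$ there. Let $\chi=\chi(x)$ be a cut-off function supported in small tubes and equal to $1$ near $\gamma$. For $\mathbf p=(p_i-p_i^0)$, put
$$g_{\mathbf p}=g+\chi\,(g^\lambda_p-g^\lambda_{p^0}),$$
and let $\psi(\mathbf p)$ be the part of $g_{\mathbf p}-g$ that is linear in $\mathbf p$. Both are smooth on $X$.

\begin{lem}\label{remove}
Let $v=(k,a)$ be integrable on $X$, with $\cL_gv=0$ on $X-\gamma$ and $\int_{x<\delta}|a|=o(\delta)$. If $v$ is $L^2$-orthogonal to all the $\cL_g(\psi(\mathbf p),0)$ and $\cL_g(0,\chi\,d\sigma_i)$, then $\cL_gv=0$ on $X$. For a straight line in Euclidean space, and locally integrable $v$ of non-zero frequency along the line, the same holds without the orthogonality hypothesis.
\end{lem}
\begin{proof}
Let $\psi$ be a smooth symmetric tensor. Each $\gamma_i$ persists as a closed geodesic of $g+s\psi$, by non-degeneracy. Its length varies smoothly, as do the axis and angle of its non-trivial holonomy. Differentiating the Fermi coordinates in $s$ gives
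$$\psi=\Lie_\xi g+\psi(\mathbf p)+\psi',$$
where $\psi'$ vanishes to second order on $\gamma$. Likewise, a smooth $1$-form is the sum of an exact form, a combination of the $\chi\,d\sigma_i$, and a form vanishing along $\gamma$.

The distribution $\cL_gv$ annihilates the first two terms of each sum. As it is supported on $\gamma$, we may multiply the third term by $\chi(x/\delta)$. Applying $\cL_g$ to the product gives a tensor bounded by $C$, or a form bounded by $C/\delta$, supported in $\{x\leq C\delta\}$. Its pairing with $v$ tends to zero with $\delta$.

In the Euclidean case, the linearized Fermi construction amounts to inverting $\partial_\tau^2$ and $\partial_\tau$ along the line. At non-zero frequency this can be done without the middle terms.
\end{proof}

Let $\Omega_\theta=\sin\vartheta\,d\vartheta\wedge(d\varphi+\theta\,d\sigma)$, and write $\Omega=\Omega_0$.

\begin{lem}\label{coulomb}
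There is a closed and co-closed $2$-form $\mathcal F$ on $X-\gamma$ which near $\gamma_i$ equals $q_i\Omega_{\theta^0}+d\mathsf b$, with $\mathsf b=O(x^{1-\eta/2})$.
\end{lem}
\begin{proof}
The form $d\chi\wedge\Omega_{\theta^0}$ is Poincar\'e dual to $\pm4\pi\gamma_i$. So \eqref{neutral} lets us extend the forms $q_i\Omega_{\theta^0}$ from small tubes to a closed form $\mathcal F_0$ on $X-\gamma$. Since $\star\Omega_{\theta^0}=\pm d(x^{-1}d\tau)+O(1)$, the distribution $d^*\mathcal F_0$ is a form of size $O(x^{-1})$, and so are all its $\sigma$-derivatives.

Solve $\Delta\mathsf b'=-d^*\mathcal F_0$ on $X$, and set $\mathcal F=\mathcal F_0+d\mathsf b'$. By elliptic regularity and induction, every $\partial_\sigma^j\mathsf b'$ is in $W^{2,p}$ near $\gamma$, for all $p<3$. Hence $\mathsf b'$ is smooth along $\gamma$, and is H\"older of every exponent less than $1$ in the three normal variables. To get $\mathsf b$, subtract a smooth closed form, defined near $\gamma$, that agrees with $\mathsf b'$ along $\gamma$. Scaled interior estimates bound the derivatives.
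\end{proof}

Our black holes are the Riemannian Kerr-Newman solutions with cosmological constant \cite{car}:
\begin{align*}
h^{KN}&=\mathsf S\Bigl(\frac{dr^2}{\Delta_r}+\frac{d\vartheta^2}{\Delta_\vartheta}\Bigr)+\frac{\Delta_r}{\mathsf S}\,\alpha_1^2+\frac{\Delta_\vartheta\sin^2\!\vartheta}{\mathsf S}\,\alpha_2^2,\\
F^{KN}&=\Xi\ d\Bigl(\frac{e\,r\,\alpha_1+q\cos\vartheta\,\alpha_2}{\mathsf S}\Bigr).
\end{align*}
Here $\mathsf S=r^2-\sa^2\cos^2\!\vartheta$, $\Delta_\vartheta=1-\lambda\sa^2\cos^2\!\vartheta$, $\Xi=1-\lambda\sa^2$, and
\begin{gather*}
\Delta_r=(r^2-\sa^2)(1-\lambda r^2)-2\mathsf m r+\Xi^2(q^2-e^2),\\
\alpha_1=d\tau+\frac{\sa\sin^2\!\vartheta}{\Xi}(d\varphi+\theta\,d\sigma),\qquad
\alpha_2=\sa\,d\tau-\frac{r^2-\sa^2}{\Xi}(d\varphi+\theta\,d\sigma).
\end{gather*}
Put $r=x+\varrho$. The solution extends smoothly over $x=0$ if
$$\Delta_r(\varrho)=0,\qquad T\Delta_r'(\varrho)=4\pi(\varrho^2-\sa^2),\qquad T\sa\,\Xi=\theta(\varrho^2-\sa^2).$$
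Take $q=\eps q_i$, $e=o(\eps)$, and $p$ near $p^0$. By the implicit function theorem, these three equations determine $\varrho$, $\mathsf m$ and $\sa$, with $\varrho\sim\mathsf m\sim\eps|q_i|$ and $|\sa|\leq C\eps^2$. The point is that $T$ and $\theta$ remain free as $\eps\to0$.

Take $\rho=x+\eps$ and $\Delta_0=x(x+4\pi\varrho^2/T)$. Then $\Delta_r=\Delta_0(1+O(\rho^2))$, and $\alpha_2(\partial_\sigma)$ vanishes at $x=0$. Substitution now gives two approximations. On the whole tube,
\begin{equation}\label{inner}
\begin{aligned}
h^{KN}&=h^{sym}+O(\rho),& h^{sym}&=\frac{\Delta_0}{r^2}d\tau^2+\frac{r^2}{\Delta_0}dx^2+r^2g_{S^2},\\
F^{KN}&=F^{sym}+O(\eps/\rho),& F^{sym}&=q\Omega+e\,d(r^{-1}d\tau).
\end{aligned}
\end{equation}
Where $x\geq\eps$,
\begin{equation}\label{outer}
h^{KN}=g_p^\lambda+O(\eps/x),\qquad F^{KN}=q\Omega_\theta+d\bigl(e\,x^{-1}d\tau+O(\eps^2/x^2)\bigr).
\end{equation}

\section{A Liouville Theorem}\label{models}

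Rescaling the tube leads to four solutions with $\lambda=0$, each of the form $h=V\,d\tau^2+V^{-1}dx^2+\rho^2g_{S^2}$ on a product $\Sigma\times S^2$:
$$\begin{array}{llllll}
(\mathrm E)&V=1,&\rho=x,&F=0,&w=x;\\
(\mathrm R)&V=x^2/(x+1)^2,&\rho=x+1,&F=\Omega,&w=x;\\
(\mathrm H)&V=x^2,&\rho=1,&F=\Omega,&w=x;\\
(\mathrm D)&V=x(x+1),&\rho=1,&F=\Omega,&w=x+1.
\end{array}$$
In the first three, $x>0$ and $\tau\in\RR$. In (D), $x\geq0$ and $\tau\in\RR/4\pi\ZZ$. Thus (E) is Euclidean space minus a line, and (R) is the extremal Reissner-Nordstr\"om solution. Both (H) and (D) are $\HH^2\times S^2$, in horocyclic and polar coordinates respectively.

A {\em mode} is a complex-valued field that depends on $\tau$ through $e^{-i\omega\tau}$, with $\omega\in\RR$, and is $SO(3)$-isotypic of some degree $\ell$. Put $\kappa=\eta$ if $\ell=0$ and $\kappa=-\eta$ if $\ell\geq1$, and set
$$\varpi_\pm=w^{-2}\rho^{\mp\eta}(w/\rho)^{-\kappa}.$$

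\begin{prop}\label{liouville}
On any of the four models, let $v=(k,a)$ be a mode with $\cL v=0$, $k=O(\varpi_+)$ and $a=O(\varpi_-)$. Then $v=\cK(\xi,\phi)$ for a mode of the same frequency and degree with $|\xi|\leq C\rho\varpi_+$ and $|\phi|\leq C\rho\varpi_-$.
\end{prop}

Note that if $\omega\neq0$, the derivative bounds make $v$ decay faster than any power at an end where $\sqrt V/\rho\to0$.

\begin{proof}[Proof for {\rm(E)}]
Here $v$ is locally integrable on $\RR^4$. Solve for $(\xi,\phi)$ so that $v'=v-\cK(\xi,\phi)$ is in harmonic and Lorenz gauge. This is done by convolving with first derivatives of the Yukawa kernel, which are bounded by $C|y|^{-2}$ on $\RR^3$. Thus $\xi=O(x^{-1-\eta})$ and $\phi=O(x^{-1+\eta})$.

If $\omega\neq0$, Lemma \ref{remove} shows that $v'$ is harmonic on all of $\RR^4$. Being tempered, it vanishes. If $\omega=0$, its components are harmonic on $\RR^3-\{0\}$ and bounded by a non-integral power of $x$, so they again vanish.
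\end{proof}

For the other models, put $t=1/\rho$. Then $t^2h=g_\Sigma+g_{S^2}$ is K\"ahler for both orientations, with K\"ahler forms $2F^\pm$. We write $g_\Sigma=ds^2+b^2d\tau^2$. On (R) and (H) we take $s=-\log x$, so that $b=dt/ds=t(1-t)$ on (R). Any nearby pair $(h,F)$ determines almost-complex structures $J^\pm$ by way of $F^\pm$. Their Nijenhuis tensors vanish on the models, so their linearizations $N^\pm$ are gauge invariant. They are $O(\rho\varpi_-)$ when measured by $t^2h$.

The next lemma is a Riemannian form of the mode stability of Moncrief \cite{mon}. The equation we derive is a version of Chandrasekhar's \cite[Chapter 5]{cha}.

\begin{lem}\label{nijenhuis}
If $\ell\geq1$, then $N^\pm=0$.
\end{lem}
\begin{proof}
By the symmetry $\tau\mapsto-\tau$, it suffices to treat $N=N^+$. Given a solution, choose $f$ so that $2F^+$ has length $\sqrt2$ for $f^2h$. As in \cite[\S1]{leb2}, the tensor $f\Ric+2\Hess f$ of the metric $f^2h$ is then $J^+$-invariant.

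We linearize this condition at $f=t$. Since the variation of $F^+$ is closed, we can locally choose a gauge in which it is zero. The variation of $f^2h$ then consists of a symmetric tensor $\mu_{\bar a\bar b}$ and its counterpart of type $(2,0)$, which is treated in the same way. The $(0,1)$-vectors vary by $-\frac12{\mu_{\bar a}}^c\partial_c$. Up to a constant, $N=D\mu$, where
$$(D\mu)_{\bar a\bar b\bar c}=\nabla_{\bar a}\mu_{\bar b\bar c}-\nabla_{\bar b}\mu_{\bar a\bar c},\qquad
(D^*N)_{\bar a\bar b}=\nabla^{\bar c}(N_{\bar a\bar c\bar b}+N_{\bar b\bar c\bar a}).$$
Taking the variation of type into account, the $(0,2)$-part of $\Ric$ varies by $\frac12D^*N$. That of $2\Hess f$ varies by
$$2\nabla_{\bar a}\nabla_{\bar b}\dot f-(N_{\bar a\bar c\bar b}+N_{\bar b\bar c\bar a})\nabla^{\bar c}t-i\Lie_{J\nabla t}\mu_{\bar a\bar b}.$$
Now $D$ annihilates $\nabla_{\bar a}\nabla_{\bar b}\dot f$ and commutes with $\Lie_{J\nabla t}$. So $n=t^{-2}N$ globally satisfies
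\begin{equation}\label{teuk}
D(t^3D^*n)=2it^2\Lie_{J\nabla t}n ,
\end{equation}
where $J\nabla t=\partial_\tau$ on (R), and $J\nabla t=0$ on (H) and (D).

Use a unitary frame, with index $1$ for $\Sigma$ and $2$ for $S^2$. Expand $n_{\bar1\bar2\bar1}$ and $n_{\bar1\bar2\bar2}$ in spin-weighted harmonics, with coefficients $n_1(s)$ and $n_2(s)$. If $\ell=1$, then $n_2=0$. Put
$$\Lambda=\ell(\ell+1),\qquad m=\sqrt{\Lambda-2},\qquad A_j=\partial_s+(jb'-\omega)/b .$$
Then \eqref{teuk} is the Euler-Lagrange equation of
$$I=\int\Bigl(2\Lambda|n_1|^2+2|A_1n_2|^2+|mn_2-A_2n_1|^2-\frac{4\omega}t\bigl(|n_1|^2+|n_2|^2\bigr)\Bigr)t^3b\,ds,$$
with the last term omitted on (H) and (D).

We claim that integration by parts produces no boundary terms. As $x\to\infty$, the bound on $N$ gives $t^3b\,|n|(|n|+|\nabla n|)\to0$. As $x\to0$ on (R) or (H), there is rapid decay if $\omega\neq0$. If $\omega=0$, the system has a regular singular point at $x=0$. For exponents $x^{-\nu}$, the indicial matrix is
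$$\begin{pmatrix}2\Lambda-(\nu+1)(\nu-2)&m(\nu+1)\\-m(\nu-2)&m^2-2\nu(\nu-1)\end{pmatrix}.$$
The roots are $\ell,\ \ell+2,\ 1-\ell,\ -1-\ell$ if $\ell\geq2$. If $\ell=1$, only the first entry occurs, and they are $3,-2$. None lies in $(-1,2)$, so $n=O(x^{-2+\eta})$ improves to $n=O(x^{1/2})$. This proves the claim, and hence $I=0$.

On (H) and (D), it follows at once that $n=0$. On (R), put $y=1-t$. For the measure $t^3b\,ds$ we have $A_2^\dagger=-\partial_s+(b'-\omega)/b-3y$, and
\begin{align*}
\|A_1u\|^2&=\|A_2^\dagger u\|^2+\textstyle\int(1-3t^2)|u|^2\,t^3b\,ds,\\
\|(A_j+2y)u\|^2&=\|A_ju\|^2+\textstyle\int\bigl(4(j-1)(1-t)(1-2t)-4\omega/t\bigr)|u|^2\,t^3b\,ds .
\end{align*}
Moving $A_2$ across the cross term of $I$, and using these identities, we obtain
\begin{multline*}
I=\|(A_2+2y)n_1\|^2+\|(A_1+2y)n_2\|^2+\|mn_1-A_2^\dagger n_2\|^2\\
+\int\Bigl((\Lambda-2+12t-8t^2)|n_1|^2+(\Lambda-1-3t^2)|n_2|^2\Bigr)t^3b\,ds .
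\end{multline*}
Since $0<t<1$, and since $\Lambda\geq6$ whenever $n_2$ is present, $n=0$.
\end{proof}

We will use two elementary facts.
\begin{itemize}
\item[(a)] A function on $\HH^2$ with pure-trace Hessian is a constant plus a linear function on the hyperboloid. If it tends to $0$ as $x\to\infty$, it vanishes.
\item[(b)] Let $\psi$ be a function on $\Sigma$ such that $d\psi$ is a mode with $|d\psi|_{g_\Sigma}\leq C\varpi$, where $\varpi$ is $\varpi_+$ or $\rho\varpi_-$. Then, after subtracting a constant, $\psi$ is a mode with $|\psi|\leq C\varpi$.
\end{itemize}
To see (b), integrate inward from $x=\infty$. The limit of $\psi$ there is independent of $\tau$, because $b\varpi\to0$.

\begin{lem}\label{gauge}
If $\ell\geq1$, then $v=\cK\zeta$ for some $\zeta$.
\end{lem}
\begin{proof}
Let $Y$ denote a spherical harmonic of degree $\ell$; we suppress sums over a basis. The two eigenspaces of $F\circ F$ are orthogonal. To first order they are the graphs of maps $B:T\Sigma\to TS^2$ and $B':TS^2\to T\Sigma$. The variations of $F$ and $\star F$ are
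$$\mathsf u\,\Omega+\mathsf e\vol_\Sigma-\,\Omega(B\cdot,\cdot)-\Omega(\cdot,B\cdot),\qquad
\mathsf u'\vol_\Sigma+\,\mathsf e\,\Omega-\vol_\Sigma(B'\cdot,\cdot)-\vol_\Sigma(\cdot,B'\cdot),$$
where $\vol_\Sigma$ is the area form of $g_\Sigma$, and $\mathsf u'=\mathsf u+\frac12\tr k_{\Sigma\Sigma}-\frac12\tr k_{SS}$.

Both $J^+$ and $J^-$ are integrable exactly when each eigenspace has pure-trace symmetrized second fundamental form. So Lemma \ref{nijenhuis} says that
\begin{equation}\label{umbilic}
\bigl[P(\rho^{-2}k_{SS})+\Lie_{B(P)}g_{S^2}\bigr]_0=0,\qquad
\bigl[Q(k_{\Sigma\Sigma})+\Lie_{B'(Q)}h_{\Sigma\Sigma}\bigr]_0=0
\end{equation}
for all vector fields $P$ on $\Sigma$ and $Q$ on $S^2$.

If $\ell\geq2$, use the spherical part of $\xi$ to make $k_{SS}$ pure trace. Then $B=0$ by \eqref{umbilic}, and $dF=0$ gives $\mathsf e=0$ and $\mathsf u=cY$ for a constant $c$. If $\ell=1$, then $k_{SS}$ is already pure trace, and we instead arrange that $a=AY$ for a $1$-form $A$ on $\Sigma$. Then $\mathsf u=0$ and $\mathsf e=(\star dA)Y$.

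In both cases, use the $\Sigma$-part of $\xi$ to arrange that $B'=Z\otimes\star dY$. Separating exact and co-exact parts in \eqref{umbilic} shows that $k_{\Sigma\Sigma}$ is pure trace and that $Z$ is conformal. The equation $d\star F=0$ says that $\mathsf u'=0$, and that $d_\Sigma\mathsf e$ is a fixed non-zero multiple of $Y\iota_Z\vol_\Sigma$. Thus $Z$ is a Killing field of $g_\Sigma$, and its potential is proportional to $\mathsf e$.

We claim that $\mathsf e=0$ when $\ell=1$, too. On (H) and (D) this follows from (a), because $\mathsf e$ is gauge invariant and decays. On (R) we must have $\mathsf e=(c_0+c_1t)Y$. The co-exact part of $k_{\Sigma S}$ is $\rho^2A'\otimes\star dY$, where $A'=\pm A\pm Z^\flat$. Hence
$$\star dA'=\pm(c_0+c_1t)+Cc_1(2t-6t^2+4t^3),\qquad C\neq0.$$
This is gauge invariant and $O(t^{2+\eta})$, so $c_0=c_1=0$, as claimed.

It follows that $Z=0$. For $\ell=1$, $A$ is closed, and can be removed by a rotation of $S^2$ depending on the point of $\Sigma$. To first order, the metric is now
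$$(t+\dot f)^{-2}\bigl(g_\Sigma+(1+cY)g_{S^2}\bigr),$$
where $c=0$ if $\ell=1$, and $F=(1+cY)\Omega$. By \eqref{em}, its Ricci tensor is block diagonal, with pure-trace blocks. Hence $\dot f=c'Y$ for a constant $c'$, and $c'=0$ if $\ell\geq2$. The variation of the scalar curvature is $(\Lambda-2)t^2cY$ if $\ell\geq2$, and is $-12t^2c'Y$ if $\ell=1$. So $c=c'=0$. What remains of $a$ is closed, hence exact.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville} for {\rm(R), (H), (D)}]
Suppose first that $\ell\geq1$, so that $v=\cK(\xi,\phi)$. It suffices to bound $\xi$, since $\phi$ is then determined on each sphere by $a$. If $\ell\geq2$, then $[k_{SS}]_0$ determines the spherical part of $\xi$, and $k_{\Sigma S}$ determines the rest, with the required bounds.

If $\ell=1$, write $\xi=YP+\psi_1\nabla Y+\psi_2J\nabla Y$, where $P$ is tangent to $\Sigma$. The co-exact part of $k_{\Sigma S}$ gives $d\psi_2$. So (b) bounds $\psi_2$, after subtracting a Killing field. The co-exact part of $a$ on the spheres gives $\psi_1$, and then $k_{\Sigma S}$ gives $P$. These bounds suffice wherever $\rho$ is bounded.

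At the flat end of (R), the squared norm of the Weyl tensor is asymptotic to a multiple of $x^{-6}$, and its variation is $O(x^{-7-\eta})$. Hence $dx(P)\to0$. Integrating $k_{xx}$ from infinity gives $dx(P)=O(x^{-1-\eta})$. Now $k_{SS}$ gives $\psi_1=O(x^{-2-\eta})$, and $k_{\Sigma S}$ gives $P=O(x^{-1-\eta})$.

Finally, let $\ell=0$. Then $da=\mathsf e\vol_\Sigma$, and Maxwell's equation makes $\mathsf e$ constant. As $\mathsf e$ decays, $a=d\phi$, and (b) applies.

Write $h=d\mathsf r^2+U^2d\tau^2+\rho^2g_{S^2}$. Solve
$$2\partial_{\mathsf r}\xi^{\mathsf r}=k_{\mathsf{rr}},\qquad U^2\partial_{\mathsf r}\xi^\tau+\partial_\tau\xi^{\mathsf r}=k_{\mathsf r\tau}$$
inward from $x=\infty$. Since $\varpi_+$ and $U\varpi_+$ decrease like powers of $w$, we get $|\xi|\leq C\rho\varpi_+$. After subtracting $\Lie_\xi h$, only $U$ and $\rho$ vary, and $\dot U/U$ and $\dot\rho/\rho$ are $O(x^{-2-\eta})$ as $x\to\infty$.

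On (H) and (D), the equations make $\Hess\dot\rho$ pure trace, so $\dot\rho=0$ by (a). On (R), they imply as usual that the mass $\mathsf m$ defined by $|d\rho|^2=1-2\mathsf m/\rho+\rho^{-2}$ is constant. Linearizing this relation and using the decay gives first $\dot{\mathsf m}=0$ and then $\dot\rho=0$.

The scalar curvature equation now reads $\partial_{\mathsf r}(U^2\partial_{\mathsf r}(\dot U/U))=0$. No non-zero solution decays faster than $x^{-2}$, so $\dot U=0$. On (D), $\xi$ extends smoothly across $x=0$. Indeed, $k$ is a smooth curvature-preserving variation of $\HH^2$, so it is a Lie derivative near the center, and Killing fields extend across a puncture.
\end{proof}

\section{The Surgery Theorem}\label{gluing}

Our approximate solutions depend on parameters $\pi=(\mathbf p,\mathbf e)$, where $\mathbf e=(e_i,c_i)$. We assume that
\begin{equation}\label{ball}
\|\pi\|:=\eps^{\eta}|\mathbf p|+\eps^{-\eta}|\mathbf e|\leq\eps^{1-3\eta/4}.
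\end{equation}
In particular, $e_i=o(\eps)$. Let $\beta=\beta(x/\eps)$ vanish for $x\leq\eps$ and equal $1$ for $x\geq2\eps$. By \eqref{outer}, where $x\geq\eps$ we have $F^{KN}=\eps q_i\Omega_{\theta^0}+dA$, with
$$A=(e_i/x+c_i)\,d\tau-\eps q_i(\theta-\theta^0)\cos\vartheta\,d\sigma+O(\eps^2/x^2).$$
Define $z_0=(h_0,F_0)$ on $X_\gamma$ by the two compatible formul{\ae}
$$z_0=\begin{cases}\bigl(h^{KN}+\beta(g_{\mathbf p}-g_p^\lambda),\ F^{KN}+\eps\,d(\beta\mathsf b)\bigr)&\text{near $x=0$},\\[2pt]
\bigl(g_{\mathbf p}+\chi(h^{KN}-g_p^\lambda),\ \eps\mathcal F+d(\chi A)\bigr)&\text{for $x\geq2\eps$}.\end{cases}$$
The main effect of the parameters on $\cE(z_0)$ is described by the linear map
$$\Psi\pi=\cL_g\bigl(\psi(\mathbf p),\ \textstyle\sum_i\chi\,(e_i/x+c_i)\,T_i^0d\sigma\bigr),$$
computed on $X-\gamma$. Its two components are $O(|\mathbf p|)$ and $O(|\mathbf e|/x)$.

Our background metric will equal $h^{sym}$ for $x\leq\eps$ and $h_0$ for $x\geq2\eps$. Put $\rho=x+\eps$ and $w=x+\eps^2$. After multiplication by $\rho^{-2}$, the background metric has uniformly bounded geometry. Away from the central spheres, its $\sigma$-circles have length comparable to $w/\rho^2$. Define
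$$\|S\|_j^2=\sum_{i\leq j}\int|\rho^i\nabla^iS|^2\rho^{-4}d\mu ,$$
and define the negative Sobolev norms by duality.

Let $\nu$ be a smooth positive function of $w/\eps$, equal to $w/\eps$ for $w\leq\eps/2$ and to $1$ for $w\geq\eps$. Let $\Pi$ denote averaging over $SO(3)$. Our weight is the self-adjoint operator
$$\cW=\rho^{-1}w^{-3/2}(\rho/\eps)^{\mp\eta}\bigl(\nu^{-\eta}\Pi+\nu^{\eta}(1-\Pi)\bigr).$$
The upper sign applies to $k$ and $\xi$, and the lower sign to $a$ and $\phi$. Notice that $\Pi$ only matters in the throat, where $x\leq\eps$.

\begin{lem}\label{error}
$\|\rho^4\cW(\cE(z_0)-\beta\Psi\pi)\|_3\leq C\eps^{1-\eta/2}$.
\end{lem}
\begin{proof}
There is no error for $x\leq\eps$. Elsewhere in the tube, $z_0$ differs from $(g_p^\lambda,0)$ by two terms. One is a black-hole term of size $\eps/x$, which by itself gives an exact solution. The other is a tidal term, with metric part $O(x^2)$ and potential $O(\eps x^{1-\eta/2})$. Estimating their interaction, we find that the metric component of $\rho^2(\cE(z_0)-\beta\Psi\pi)$ is
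$$O(\eps x+\eps^2x^{-\eta/2}+|\mathbf p|^2x^2).$$

For the Maxwell component, note that $F^{KN}$ is co-closed for $h^{KN}$, and that its leading terms in \eqref{outer} are co-closed for $g^\lambda_p$. So, at a cost of $O(\eps^2x^{-\eta/2})$, we may replace $h_0$ by $g_{\mathbf p}$ and $F^{KN}$ by these leading terms. Setting $\mathbf p=0$ costs a further $O(\eps|\mathbf p|x^{1-\eta/2})$. Since $\mathcal F$ is co-closed, what remains is the contribution of $\Psi\pi$. The same bounds evidently hold where $x$ is bounded below, and where $\eps\leq x\leq2\eps$.

To compute the norm, we divide these errors by $x(x/\eps)^{\pm\eta}$ and take $L^2$ norms with respect to $dx/x$. The result follows from \eqref{ball}.
\end{proof}

Let $\mathcal A$ be a finite-dimensional space of closed $1$-forms on $X$ that vanish on the tubes and represent all the classes vanishing on every $\gamma_i$. With $\cL$ and $\cK$ computed at $z_0$, set
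$$\cP(u,\zeta,\alpha,\pi')=\rho^4\cW(\cL u+\beta\Psi\pi')+\cW^{-1}(\cK\zeta+(0,\alpha)),\qquad\alpha\in\mathcal A .$$
We give the target the norm $\|\cdot\|_3$, and the domain the Hilbert norm equivalent to
$$\|\rho^2\cW u\|_5+\|\rho^{-1}\cW^{-1}\zeta\|_4+\eps^\eta|\alpha|+\|\pi'\| .$$

The operator $\cP$ is uniformly bounded. Indeed, the terms coupling $k$ to $a$ have size $\eps/\rho$, so conjugation by the weights leaves them $O((\eps/\rho)^{1-2\eta})$. In the throat, \eqref{inner} shows that $z_0$ is within $O(\eps)$ of a spherically symmetric pair. So the terms that fail to commute with $\Pi$ have norm at most $C\eps^{1-2\eta}$ after conjugation.

\begin{prop}\label{inverse}
For small $\eps$ and all $\pi$ satisfying \eqref{ball}, $\cP$ has a uniformly bounded right inverse.
\end{prop}
\begin{proof}
We must show that $\|\tilde v\|_{-3}\leq C\|\cP^*\tilde v\|$. If $v=\cW\tilde v$, then $\cP^*\tilde v$ consists of the functionals
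\begin{gather}
u\mapsto\int\langle v,\cL u\rangle\,d\mu,\qquad\pi'\mapsto\int\langle v,\beta\Psi\pi'\rangle\,d\mu,\label{dual1}\\
(\zeta,\alpha)\mapsto\int\langle\cW^{-1}v,\cW^{-1}(\cK\zeta+(0,\alpha))\rangle\,\rho^{-4}d\mu .\label{dual2}
\end{gather}
Let $\cD\tilde v$ denote the components dual to $u$ and $\zeta$. Up to the small error just described, $\cD$ is given on the image and kernel of $\Pi$ by uniformly overdetermined elliptic systems. Hence
\begin{equation}\label{elliptic}
\|\tilde v\|_{-3}\leq C(\|\cD\tilde v\|+\|\tilde v\|_{-4}),
\end{equation}
and this estimate can be localized to shells of bounded width in $\log w$.

Suppose that $\eps_j\to0$, $\|\tilde v_j\|_{-3}=1$ and $\cP^*\tilde v_j\to0$. We pass freely to subsequences, and discard constant factors in the weights when taking limits.

\smallskip\noindent{\em Step 1: the limit on $X-\gamma$.}
A weak limit gives a smooth solution $(k,a)$ of $\cL_g(k,a)=0$ on $X-\gamma$, with
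$$k\in L^2(x^{1+2\eta}d\mu),\qquad a\in L^2(x^{1-2\eta}d\mu),$$
for which the limiting functionals \eqref{dual1} and \eqref{dual2} vanish. By Cauchy-Schwarz, $k$ is integrable and $\int_{x<\delta}|a|\leq C\delta^{1+\eta}$. So, using the parameters $\mathbf p$ and $c_i$, Lemma \ref{remove} shows that $\cL_g(k,a)=0$ on all of $X$.

Split off the divergence-free parts of $k$ and $a$, which are smooth by ellipticity. Infinitesimal rigidity then gives $k=\Lie_\xi g$, and we also have $a=d\phi+\alpha$ with $\alpha$ smooth and closed. Here $\xi$ and $\phi$ arise from $k$ and $a$ by operators of order $-1$. The weights $x^{1\pm2\eta}$ are Muckenhoupt $A_2$ weights, so singular integrals are bounded on these spaces \cite[Chapter V]{stein}. Together with Hardy's inequality, this puts $\nabla\xi$ and $\xi/x$ in the same space as $k$, and $d\phi$ and $\phi/x$ in the same space as $a$. Thus $(\xi,\phi)$ can be approximated in these norms by fields supported away from $\gamma$.

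On $X$, the distribution $d^*d(\chi x^{-1}d\tau)$ is the sum of its pointwise value and a non-zero multiple of the current $\gamma_i$. Its pointwise value is co-closed, and so is orthogonal to $d\phi$. Hence the condition dual to $e_i$ in \eqref{dual1} says that $\oint_{\gamma_i}\alpha=0$. We may therefore take $\alpha\in\mathcal A$. Now \eqref{dual2} makes $(k,a)$ orthogonal to itself, so it vanishes.

\smallskip\noindent{\em Step 2: modes on the models.}
Let $\tilde v$ be a mode on one of the four models with $\cD\tilde v=0$. Suppose that its norms on unit shells, per unit of $\tau$, are bounded. We claim that $\tilde v=0$.

Interior estimates give $\tilde v=O(\rho w^{-1/2})$. The weight was chosen so that $v=\cW\tilde v$ then satisfies the hypotheses of Proposition \ref{liouville}. Thus $v=\cK\zeta$, where $\rho^{-1}\cW^{-1}\zeta$ also has bounded $L^2$ norms on shells.

Insert a cut-off of $\zeta$ in \eqref{dual2}. The squared $L^2$ norm of $\tilde v$ between two shells is then at most a constant times the sum of its norms on those shells. So $\tilde v\in L^2$. Its shell norms therefore tend to zero, and the same inequality gives $\tilde v=0$.

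\smallskip\noindent{\em Step 3: the central spheres.}
By \eqref{inner}, the rescaled geometry near $x=0$ converges to (D), up to the sign of $F$. Each mode of a weak limit of the $\tilde v_j$ vanishes by Step 2.

By Step 1 and \eqref{elliptic}, we now have $\tilde v_j\to0$ strongly on compact subsets of both $X-\gamma$ and (D). After cutting off and renormalizing, we may assume that $\tilde v_j$ is supported in the region
$$R_j\eps_j^2\leq x\leq1/R_j$$
of a single tube, where $R_j\to\infty$, and that we still have $\cD\tilde v_j\to0$.

\smallskip\noindent{\em Step 4: the intermediate region.}
In this region, \eqref{inner} shows that $\cD$ differs by $o(1)$ from the corresponding operator for the extremal Reissner-Nordstr\"om solution of mass $\varrho$, with $\tau$ periodic. We replace $\cD$ and the norms by these, which are invariant under $S^1\times SO(3)$. Some mode of $\tilde v_j$ then satisfies $\|\cD\tilde v_j\|\leq\delta_j\|\tilde v_j\|_{-3}$, where $\delta_j\to0$.

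A partition of unity lets us assume that this mode is supported in an interval of length $1/\delta_j$ in $\log x$, at the price of multiplying the right side by a constant. Normalize it so that its largest norm on a unit shell is $1$, attained near $x=x_j$. Then $\|\cD\tilde v_j\|\leq C\delta_j^{1/2}$.

By \eqref{elliptic}, the $H^{-4}$ norm near that shell is bounded below. So the degree of the mode is bounded, and so is its frequency measured at the scale of that shell. Rescale about $x_j$, measuring norms per unit of the rescaled $\tau$. We obtain a non-zero limiting mode with $\cD\tilde v=0$ and bounded shell norms. It lives on (E), (R) or (H), according as $x_j/\eps_j$ tends to $\infty$, to a positive number, or to $0$. This contradicts Step 2.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surgery}]
For each $\pi$ in the ball \eqref{ball}, consider the equation
\begin{equation}\label{full}
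\rho^4\cW\bigl(\cE(z_0+u)+\beta\Psi(\pi'-\pi)\bigr)+\cW^{-1}\bigl(\cK_{z_0+u}\zeta+(0,\alpha)\bigr)=0 .
\end{equation}
Its left side is the sum of the error in Lemma \ref{error}, the linear term $\cP(u,\zeta,\alpha,\pi')$, and a remainder of at least quadratic order.

The operator $\cW$ differs from the scalar $\rho^{-1}w^{-3/2}$ by a factor which, like its inverse, has norm at most $C\eps^{-\eta}$. Also $w^{3/2}/\rho$ is bounded, and $H^3$ is an algebra. So on a ball of radius $\delta\ll\eps^\eta$ the remainder has Lipschitz constant at most $C\eps^{-3\eta}\delta$.

Use the right inverse $\cP^*(\cP\cP^*)^{-1}$, which depends continuously on $\pi$. The contraction mapping theorem gives a solution of \eqref{full} of norm at most $C\eps^{1-\eta/2}$, depending continuously on $\pi$. For small $\eps$, the map $\pi\mapsto\pi'$ therefore sends the ball \eqref{ball} to itself. By Brouwer's theorem, we can arrange that $\pi'=\pi$.

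Put $z=z_0+u$, and pair \eqref{full} with its own second term, using the measure $\rho^{-4}d\mu$. By \eqref{noether}, the result is the squared norm of that term. So the term vanishes, and $\cE(z)=0$.

The metric is $C^{2,1/2}$ and the $2$-form is $C^1$, so both are smooth in harmonic coordinates by \cite[Proposition 4]{leb2}. Since $u$ tends to zero in the scaled $C^2$ norm, the solutions converge to $(g,0)$ away from $\gamma$. Near the central spheres their rescalings converge to $\HH^2\times S^2$, so they are not Einstein.
\end{proof}

\section{Compact Examples}\label{examples}

Let $X=\tilde X/\Gamma$ be a compact oriented real or complex hyperbolic $4$-manifold. Its sectional curvature is negative. So its closed geodesics are non-degenerate, and it is infinitesimally rigid by Koiso's theorem \cite[Corollary 12.73]{bes}.

We need geodesics that are simple and disjoint. Luo and Markovi\'c \cite{lm} recently proved that most closed geodesics in a closed real hyperbolic manifold of dimension at least $3$ are simple; see also \cite{hy}. But our geodesics must lie in prescribed cosets, so we give a separate argument.

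It rests on a theorem of Becker and Breuillard \cite[Theorem 1.3]{bb}. Let $\mathbf G$ be a connected semisimple real algebraic group, and let $S\ni1$ be a finite set generating a Zariski-dense subgroup. Then a product of $n$ independent uniformly chosen elements of $S$ lies in a given proper subvariety with probability at most $Ce^{-cn}$. Here $c>0$, and the constants depend on the subvariety only through its degree.

\begin{lem}\label{simple}
Let $\mathcal N\neq1$ be a normal subgroup of $\Gamma$, and let $s_0\in\Gamma$. Then some element of $s_0\mathcal N$ is represented by a simple closed geodesic which has non-trivial holonomy and avoids any given finite set of closed geodesics.
\end{lem}
\begin{proof}
Let $\mathbf G$ be the simple adjoint group of $\tilde X$. Since $\Gamma$ is Zariski dense, so is $\mathcal N$, and we can choose $S\subset\mathcal N$ as above. Consider a random word $\gamma=s_0s_1\cdots s_n$.

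Three kinds of elements of $\mathbf G(\RR)$ must be avoided:
\begin{itemize}
\item the identity, and translations with trivial holonomy;
\item those whose axis meets a given geodesic;
\item those whose axis contains both $p$ and $up$ for some $p$, where $u\in\Gamma-\{1\}$ is given.
\end{itemize}
Each set is semi-algebraic, of uniformly bounded complexity. Each has empty interior; in the last two cases, this is because the axes in question form a set of dimension at most $4$ in the $6$-dimensional space of geodesics. So each lies in a proper subvariety of bounded degree.

Fix $o\in\tilde X$, and let $x_i$, $i\in\ZZ$, be the partial products of the periodically extended word. In a Gromov-hyperbolic space, a geodesic lies within $C\log n$ of any path of length $Cn$ with the same endpoints \cite[III.H.1.6]{bh}. Apply this to a fixed large power of $\gamma$. As translation lengths in $\Gamma$ are bounded below, every point of the axis of $\gamma$ is within $C\log n$ of some $x_io$.

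Suppose that the closed geodesic is not simple, or is multiply covered. Then some cyclic permutation $s_js_{j+1}\cdots$ of $\gamma$ is of the third kind, with $u=s_j\cdots s_{i-1}b$. Here $0\leq i-j\leq(n+1)/2$ and $d(o,bo)\leq2C\log n$. There are polynomially many choices of $(i,j,b)$. For each, the permuted word contains a block of at least $n/4-2$ consecutive random letters that do not occur in $u$. Conditioning on the other letters, we see that the event has exponentially small probability.

Similarly, if the geodesic meets one of the given geodesics, then a cyclic permutation of $\gamma$ is of the second kind, for one of polynomially many lifts. The first kind is excluded directly. So the total probability of failure tends to zero.
\end{proof}

\begin{prop}\label{kill}
Let $\mathcal N\neq1$ be the normal closure of a finite subset of $\Gamma$. There is a link in $X$ that normally generates $\mathcal N$ and has the following property. If $X_0$ is obtained by surgery on it, with any framings, then
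$$X_0\,\#\,j(S^2\times S^2)\,\#\,j'(\CP_2\#\overline{\CP}_2)$$
carries a non-Einstein solution of \eqref{em} with negative scalar curvature, for all $j,j'\geq0$.
\end{prop}
\begin{proof}
Use Lemma \ref{simple} repeatedly, keeping all the geodesics disjoint. First choose one in $[\mathcal N,\mathcal N]$, which is non-trivial by Zariski density. Let $\mathcal N_0$ be its normal closure. For each normal generator $s$ of $\mathcal N$, choose one geodesic in $s\mathcal N_0$ and one in $s^{-1}\mathcal N_0$. This link normally generates $\mathcal N$, and the sum of its homology classes is zero.

Now choose $j+j'$ further geodesics in $\mathcal N_0$. They are null-homologous in $X$ and null-homotopic in $X_0$. Surgery on each therefore adds a summand $S^2\times S^2$ or $\CP_2\#\overline{\CP}_2$, and either can be obtained by choosing the framing. Apply Theorem \ref{surgery} with all $q_i=1$.
\end{proof}

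\begin{proof}[Proof of Theorem \ref{simply}]
The Cartwright-Steger surface \cite{cs} is complex hyperbolic, with signature $1$ and $b_1=2$. Its cyclic covers, with either orientation, realize all non-zero signatures. Real hyperbolic manifolds have signature zero. So choose $X$ with $\sign(X)=\sign(M)$, and apply Proposition \ref{kill} with $\mathcal N=\Gamma$.

Then $X_0$ is simply connected and has the same signature as $M$. By Wall \cite{wall}, simply connected $4$-manifolds with isomorphic intersection forms become diffeomorphic after adding copies of $S^2\times S^2$. Indefinite unimodular forms are classified by rank, signature and parity. Finally, in the presence of a $\CP_2$ summand, $S^2\times S^2$ can be traded for $\CP_2\#\overline{\CP}_2$. The first assertion follows.

For the second, let $X$ be the Davis manifold, which is real hyperbolic and spin \cite{rt}, and choose the framings so that $X_0$ is spin.
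\end{proof}

For general $M$ we need one more lemma. Gaifullin \cite{gai} proved it with non-zero degree in place of degree one. Our argument combines the hyperbolizing pieces of Charney and Davis \cite{cd}, with wide collars as in \cite{ont}, and Scott's reflection trick \cite{sco}; compare \cite{mrs}. The use of commuting retractions follows Minasyan \cite{min}.

\begin{lem}\label{dominate}
Every compact connected oriented $4$-manifold $M$ is the target of a degree-one map from a compact connected oriented real hyperbolic $4$-manifold.
\end{lem}
\begin{proof}
{\em Step 1: a flat structure.}
We may replace $M$ by any manifold that maps to it with degree one. Represent the dual of $w_2$ by a connected oriented surface $\Sigma$. Taking connected sums with $(\pm\CP_2,\CP_1)$, we can arrange that its normal bundle is trivial. Replace $\Sigma\times D^2$ by $\Sigma\times(T^2-D^2)$. The spin structure on $M-\Sigma$ extends to the complement of $\Sigma\times\{\mathrm{pt}\}$, but not across it. So now $w_2=a\cup b$, where $a$ and $b$ are pulled back from $T^2$.

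Let $G_0=\{\pm1\}^4$ act diagonally on $T^4=\RR^4/\ZZ^4$, and let $G_0^+$ be its orientation-preserving subgroup. The sum of the real line bundles classified by $a$, $b$, $a+b$ and $0$ is flat, with holonomy in $G_0^+$, and has $w_2=a\cup b$. Oriented rank-$4$ bundles over a $3$-complex are determined by $w_2$. So this bundle is isomorphic to $TM$ over $M-\{\mathrm{pt}\}$.

Let $\bar M\to M-\{\mathrm{pt}\}$ be the associated principal $G_0^+$-bundle. By the Gromov-Phillips theorem \cite{phi}, maps from an open manifold that are transverse to a foliation satisfy the $h$-principle. Applying this to the flat $T^4$-bundle gives an equivariant immersion $\bar M\to T^4$.

Composing with multiplication by a large integer, we may assume that the one-vertex cell structure of $T^4$ pulls back to as fine a cubulation as we like. Fix a small open ball $B$ about the deleted point. Let $C\subset M$ be the union of the closed cubes that meet $M-B$.

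\smallskip\noindent{\em Step 2: a hyperbolic substitute for $T^4$.}
Let $W$ be the reflection group of the right-angled $120$-cell in $\HH^4$. Let $H_1,\dots,H_4$ be its walls through a vertex; the reflections in them generate a copy of $G_0$. The stabilizer $W_i$ of $H_i$ is generated by the standard generators that commute with the reflection in $H_i$. Killing the other generators defines retractions $\pr_i:W\to W_i$. These commute, and their product has image $G_0$.

Fix a large number $R$. Take a finite-index normal subgroup $\Gamma_0\subset[W,W]$ of $W$ that has no short non-trivial elements. Let $\Gamma_1$ be the intersection of $\Gamma_0$ with its preimages under all products of the $\pr_i$. The retractions then descend to $W/\Gamma_1$. The quotient $Z=\HH^4/\Gamma_1$ is a compact oriented manifold, and the $H_i$ project to embedded two-sided hypersurfaces $Y_i\subset Z$.

These meet in exactly one point. Indeed, such a point is given by an element of $W/\Gamma_1$ fixed by every $\pr_i$, and this must come from $G_0$. Using the signed distances from the $Y_i$, we obtain a $G_0$-equivariant map $Z\to T^4$ whose $i$-th coordinate vanishes exactly on $Y_i$. The origin has one preimage, and it is a regular point.

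Call the $\Gamma_1$-translates of the $H_i$ {\em mirrors}, and the closures of the complementary regions {\em chambers}. We claim that mirrors within distance $3R$ of each other are equal or orthogonal. Suppose that $\gamma H_j$ is that close to $H_i$. Then $\gamma\in W_iuW_j$, with the length of $u$ bounded in terms of $R$. Both in $W$ and in $W/\Gamma_1$, the double coset $W_iW_j$ is defined by the equation
$$u=\pr_i(u)\,\pr_i\pr_j(u)^{-1}\,\pr_j(u).$$
Our $u$ satisfies this modulo $\Gamma_1$, and hence exactly, if $\Gamma_0$ is deep enough. So $\gamma\in W_iW_j$, proving the claim.

Now consider a closed ball of radius $r\leq R$ about $o\in\HH^4$. The mirrors meeting it are mutually orthogonal. Let $o'$ be the point of their intersection nearest to $o$, so that $d(o,o')\leq2r$. Any other mirror that met $[o,o']$ would be orthogonal to all of them, and so could not separate $o$ from $o'$ or contain $o'$. Thus
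\begin{equation}\label{star}
\text{every chamber that meets the ball contains $o'$.}
\end{equation}

\smallskip\noindent{\em Step 3: hyperbolization.}
The space $(\bar M\times_{T^4}Z)/G_0^+$ is an oriented hyperbolic manifold with holonomy in $W$. It maps properly to $M-\{\mathrm{pt}\}$, and each vertex of $C$ has a single, regular preimage. Let $\hat C$ be the component of the preimage of $C$ that lies over a chosen vertex outside $\overline B$. Give its universal cover $\tilde C$ the path metric. The developing map $\tilde C\to\HH^4$ is locally injective, and $\tilde C$ is a union of chambers, each mapped isometrically.

By \eqref{star} and the uniqueness of lifts of segments, the chambers of $\tilde C$ that meet a ball of radius $R/2$ all have a common point. The developing map is therefore injective on their union. Suppose that two points of the ball have images at distance $r$. By \eqref{star} again, they are joined in $\tilde C$ by a broken geodesic of length at most $5r$.

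So geodesics of $\tilde C$ map to local quasi-geodesics, with fixed constants, on a scale comparable to $R$. For large $R$, these are global quasi-geodesics with universal constants \cite[Chapter 3, Theorem 1.4]{cdp}. Hence the developing map is injective, and its image is quasi-convex with a universal constant. In particular, $G=\pi_1(\hat C)$ embeds in $W$.

This group is torsion free. An element of finite order would fix a point $o$ within a universal distance of $\tilde C$. It would then fix the point $o'$ associated with the ball of radius $R$ about $o$. But $o'\in\tilde C$ by \eqref{star}, and $G$ acts freely on $\tilde C$.

\smallskip\noindent{\em Step 4: closing up.}
Let $\mathsf K$ be the intersection of all half-spaces that are bounded by walls of $W$ and contain the $1$-neighborhood of $\tilde C$. This right-angled polyhedron lies within a bounded distance of $\tilde C$, by quasi-convexity \cite[\S3]{alr}. So $\mathsf K/G$ is compact.

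Let $K$ be generated by the reflections in the sides of $\mathsf K$. Then $(K\cap[W,W])\rtimes G$ is a torsion-free, orientation-preserving subgroup of finite index in $W$. The corresponding compact hyperbolic manifold $X$ contains $\hat C$.

The map $\hat C\to M$ sends the frontier of $\hat C$ into $B$. Collapse $\overline B$ to a point, and send the rest of $X$ to that point. Counting preimages of the chosen vertex shows that, for the right orientation of $X$, this map has degree one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stable}]
Apply Lemma \ref{dominate} to $M\#(S^1\times S^3)$, and compose with the collapse to $M$. The resulting map $X\to M$ has degree one. It therefore induces a surjection onto $G=\pi_1(M)$, and by construction the kernel $\mathcal N$ is non-trivial. Since $G$ is finitely presented, Proposition \ref{kill} applies, and gives $X_0$ with fundamental group $G$.

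The trace of the surgeries is a bordism over $BG$. So $X_0$ has signature zero, and its fundamental class has the same image in $H_4(G,\ZZ)$ as that of $M$.

Choose $k_0,\ell_0\geq1$ with $\ell_0-k_0=\sign(M)$. The manifolds $X_0\#\CP_2\#\overline{\CP}_2$ and $M\#k_0\CP_2\#\ell_0\overline{\CP}_2$ have non-spin universal covers, and define the same element of
$$\Omega_4(BG)\cong\ZZ\oplus H_4(G,\ZZ).$$
By Kreck's theorem \cite[Theorem C]{kre}, two such manifolds become diffeomorphic after copies of $S^2\times S^2$ are added to each. As before, these summands can be traded for copies of $\CP_2\#\overline{\CP}_2$. Proposition \ref{kill} now provides solutions for all sufficiently large $k$ and $\ell$ with $\ell-k=\sign(M)$.
\end{proof}

\section{Concluding Remarks}

The manifolds of Theorem \ref{stable} all have signature zero, because they descend from real hyperbolic manifolds. It is natural to expect that the conclusion holds for {\em all} sufficiently large $k$ and $\ell$. This would follow if one could repeatedly blow up the present solutions, with either orientation, by gluing in Burns metrics. We have not proved that this is possible.

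Our argument gives no useful bound on $k$ and $\ell$. Some stabilization is certainly needed, as $S^1\times S^3$ shows.

Finally, the Maxwell field is essential to the construction. As $\eps\to0$, it disappears on $X-\gamma$, but the trace-free Ricci curvature has size $\eps^{-2}$ in the throats. The method therefore leaves open the corresponding question of stable existence for Einstein metrics.

\end{document}
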